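\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\opt}{\texttt{OPT}}
\newcommand{\RTI}{\textsc{MinRTI}}
\newcommand{\AND}{\textsc{and}}
\newcommand{\OR}{\textsc{or}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\LCA}{LCA}

\title{Tight Hardness for Hierarchical Clustering\\ with Conflicting Triplet Constraints}
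\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Triplet constraints are a standard way to express prior knowledge about a hierarchy. When they conflict, one would like a tree that violates as few of them as possible. This is the \emph{minimum rooted triplet inconsistency} problem. On $n$ points, a top-down minimum cut algorithm is an $(n-2)$-approximation, and it has been open whether a ratio of $n^{1-\epsilon}$ can be achieved. We show that it cannot, unless $\mathrm{P}=\mathrm{NP}$: for every $\epsilon>0$, it is NP-hard to tell whether $n^{\epsilon}$ violations suffice or $n^{1-\epsilon}$ are necessary. We view a triplet as a lock that holds two points together until a third one is cut away (compare \citealp{CNC}), and we use such locks to simulate monotone circuits. We then create the gap with a circuit that checks short lists of linear sketches of an assignment against each other. The same construction gives tight $n^{1-\epsilon}$ NP-hardness for target set selection and for the minimum satisfying assignment of a monotone circuit.
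\end{abstract}

\section{Introduction}

A hierarchical clustering of $n$ data points is a rooted binary tree with the points as its leaves. The smallest informative statement about such a tree is a \emph{triplet} $ab|c$, which asks for a cluster that contains $a$ and $b$ but not $c$. Triplets may come from users or from small phylogenies that are to be merged into a large one. If some tree satisfies all of them, the \texttt{BUILD} algorithm of \cite{Aho} finds it in polynomial time.

Triplets gathered from several sources, however, often contradict each other. In \emph{minimum rooted triplet inconsistency} (\RTI), we are given a set of $k$ triplets on $n$ points and we look for a tree that violates the fewest. We write $\opt$ for this minimum. Since the case $\opt=0$ is easy, it is natural to hope for a robust version of \texttt{BUILD}. If only a few constraints are wrong, can we find a tree that discards only a few? We show that no efficient algorithm does substantially better in the worst case than the simple ones already known.

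\paragraph{Background on Approximating \RTI.}
The top-down minimum cut algorithm of \cite{GJLO} is an $(n-2)$-approximation; see \cite{BGJ}, who also proved $\Omega(\log n)$ hardness. \cite{CDW} raised the lower bound to $2^{\log^{1-\epsilon}n}$. This leaves room for every polynomial ratio $n^{\delta}$ with $0<\delta<1$.

Two related problems have a similar gap. In \emph{target set selection}, a vertex of an undirected graph becomes active when the number of its active neighbors reaches its threshold, and we want the fewest seeds that eventually activate the whole graph. \cite{Chen} proved $2^{\log^{1-\epsilon}n}$ hardness unless NP has quasi-polynomial algorithms, and \cite{CNW} proved $n^{1/2-\epsilon}$ hardness under the planted dense subgraph conjecture. In \emph{minimum monotone satisfying assignment}, we want the fewest true inputs that satisfy a circuit of \AND\ and \OR\ gates~\citep{ABMP,DS}. The strongest NP-hardness factor we know of for it is $n^{1/(\log\log n)^{O(1)}}$, which comes from the PCP of \cite{DHK}; see \cite{Hirahara}.

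\paragraph{Our Results.}
\emph{i}) We determine the approximability of \RTI\ up to a factor of $n^{o(1)}$.

\begin{theorem}\label{th:main}
For every $\epsilon\in(0,\frac12)$, given a set of at most $n$ triplets on $n$ points, it is NP-hard to distinguish $\opt\le n^{\epsilon}$ from $\opt\ge n^{1-\epsilon}$.
\end{theorem}

The triplets are unweighted and the reduction is deterministic. As $k\le n$, the theorem rules out both an $n^{1-\epsilon}$-approximation and a $k^{1-\epsilon}$-approximation. Note that a $k$-approximation is trivial: run \texttt{BUILD}, and output any tree if it fails.

\emph{ii}) Target set selection on $n$ vertices is NP-hard to approximate within $n^{1-\epsilon}$ (Corollary~\ref{cor:tss}).

\emph{iii}) Minimum monotone satisfying assignment is NP-hard to approximate within $n^{1-\epsilon}$, where $n$ is the total size of the circuit (Corollary~\ref{cor:mmsa}). In both \emph{ii}) and \emph{iii}), a ratio of $n$ is trivial.

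\paragraph{The Reduction in Three Steps.} The proof has the following parts.

\textit{(1) Triplets as locks.} \cite{CNC} handle a constraint $ab|c$ by gluing its \emph{base} $\{a,b\}$ into a supernode, which may be unpacked only after its \emph{key} $c$ has been cut away. Their dependency digraph records which constraints must wait for which, and it is acyclic for feasible instances. Triplets act as similar locks in our infeasible instances. Locks placed in parallel form an \AND\ gate, locks placed in series form an \OR\ gate, and violating a constraint amounts to forcing a gate (Section~\ref{sec:locks}).

\textit{(2) A polynomial gap.} From a formula of size $\nu$ we build a monotone circuit that needs at most $\nu^{c_0}$ true inputs in the yes case and more than $\nu^{C}$ in the no case. Here $c_0$ is an absolute constant, while $C$ is as large as we like. This is the main technical step (Section~\ref{sec:lists}).

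\textit{(3) Amplification.} We compose this circuit with itself through expanders. The gap becomes almost as large as the circuit, and it survives when internal gates may be forced (Section~\ref{sec:amplify}).

\paragraph{Further related work.}
The closest earlier work on \RTI\ is that of \cite{CDW}, who describe the problem as a process that dissolves a multigraph; step (1) is an elementary reduction in the same spirit. The maximization version has a trivial $\frac13$-approximation, which \cite{CM} show to be optimal by a reduction from Unique Games. Random instances are studied by \cite{ACLM}. For monotone circuits of constant depth, \cite{CMV} give sublinear approximation ratios.

Steps (2) and (3) use two published results, the PCP theorem and the expanders of \cite{GUV}, and they draw on several known ideas. Consistent short lists of local assignments are central to the combinatorial gap theorem of \cite{BK}. Our way of replacing one sketch by another, one tensor factor at a time, is modeled on the sum-check protocol~\citep{LFKN} and resembles the use of rank condensers by \cite{FS}. Our dimension reduction plays the role of proof composition~\citep{AS}. Amplification by self-composition appears in \cite{ABMP}. Finally, \cite{Umans} and \cite{TUZ} use dispersers to prove strong hardness for finding a minimum weight word in a monotone set. There the set is described by a circuit that need not be built from monotone gates, which is a restriction that our reduction to triplets requires.

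\section{Triplets and Activation}\label{sec:locks}

We first define a process like the one that a top-down algorithm goes through when it unpacks supernodes.

\begin{definition}[\textbf{Activation network}]
An \emph{activation network} is a directed graph without loops or parallel arcs, in which every node is either an \AND\ node of in-degree at least one or an \OR\ node of in-degree two. Its \emph{size} is its number of arcs. Initially a set of \emph{seeds} is active. An \AND\ node becomes active once all its in-neighbors are active, and an \OR\ node once one of them is. The seeds form a \emph{target set} if every node eventually becomes active.
\end{definition}

Sections~\ref{sec:lists} and~\ref{sec:amplify} prove the following theorem.

\begin{theorem}\label{th:network}
For every $\epsilon\in(0,\frac12)$, given an integer $N$ in unary and an activation network of size at most $N$, it is NP-hard to distinguish the following cases.
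\begin{itemize}
\item Yes: some target set consists of at most $N^{\epsilon}$ nodes, all of in-degree one.
\item No: every target set has at least $N^{1-\epsilon}$ nodes.
\end{itemize}
\end{theorem}

\paragraph{Reduction from Activation to Triplets.}
Create a point $r$, a point $v$ for each node $v$, and an extra point $v'$ for each \OR\ node $v$. An \AND\ node $v$ \emph{owns} the triplets $rv|u$, one for each in-neighbor $u$. An \OR\ node $v$ with in-neighbors $u_1,u_2$ owns the two triplets
\[
rv'|u_1\qquad\text{and}\qquad v'v|u_2 .
\]
There are at most $2N+1$ points and at most $N$ triplets.

\begin{proposition}\label{prop:locks}
If some tree violates $f$ triplets, then there is a target set of at most $f$ nodes. If there is a target set of $f$ nodes of in-degree one, then some tree violates at most $f$ triplets.
\end{proposition}

\begin{proof}
Given a tree and a point $x\ne r$, let $\tau(x)$ be the depth of the lowest common ancestor $\LCA(x,r)$. A triplet $rx|y$ is satisfied exactly when $\tau(y)<\tau(x)$. Seed the owners of the violated triplets, and consider any other node $v$. If it is an \AND\ node, then $\tau(u)<\tau(v)$ for all its in-neighbors $u$. Suppose it is an \OR\ node. If $\tau(v')\le\tau(v)$, then $\tau(u_1)<\tau(v)$. Otherwise $\LCA(v,v')=\LCA(v,r)$, and $v'v|u_2$ gives $\tau(u_2)<\tau(v)$. By induction on $\tau$, every node becomes active.

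Conversely, list the nodes in an order of activation, seeds first. We build a tree top-down by cutting them away from the cluster of $r$ in this order. An \OR\ node $v$ that comes after its in-neighbor $u_1$ is cut away together with $v'$, as the cluster $\{v,v'\}$. Every other node is cut away alone. The remaining extra points are cut away last, one at a time. The triplets of an \AND\ node that is not a seed are satisfied. So are both triplets of an \OR\ node cut away with its extra point. Any other \OR\ node $v$ comes after $u_2$, since it is not a seed, and $v'$ comes after all nodes, so its two triplets are satisfied too. Each seed owns one triplet.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Theorem~\ref{th:network} with $\epsilon/2$, then Proposition~\ref{prop:locks}, and add unconstrained points until $n=2N+1$. For large $N$ we have $N^{\epsilon/2}\le n^{\epsilon}$ and $N^{1-\epsilon/2}\ge n^{1-\epsilon}$.
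\end{proof}

\section{Short Lists and Monotone Circuits}\label{sec:lists}

By the PCP theorem~\citep{AS,ALMSS}, there is a constant $\gamma>0$ for which it is NP-hard to distinguish satisfiable 3CNF formulas (\emph{yes formulas}) from those in which every assignment violates at least a $\gamma$ fraction of the clauses (\emph{no formulas}). Throughout, the formula has at most $\nu$ variables and at most $\nu$ clauses, and $\nu$ is sufficiently large in terms of all constants.

A \emph{monotone circuit} has \AND\ gates of fan-in at least one, \OR\ gates of fan-in two, and no constants. It \emph{accepts} a set of inputs if its output is true when exactly these inputs are true. This section proves the following.

\begin{theorem}\label{th:circuit}
There is an absolute integer constant $c_0$ with the following property. For every fixed integer $C\ge1$, we can turn a formula in polynomial time into a monotone circuit $\Gamma$, such that $\Gamma$ accepts some set of at most $\nu^{c_0}$ inputs for a yes formula, and accepts no set of at most $\nu^{C}$ inputs for a no formula.
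\end{theorem}

\paragraph{Notations and Definitions.}
Put $g=\nu^C$ and $\lambda=\lceil\log\nu\rceil$, with logarithms in base two. Let $E$ be the space of $\F_2$-linear forms in the variables. A \emph{view} is a subspace $U\le E$, and a \emph{system} $\V$ is a set of views. An \emph{assignment} to $U$ is an element $\sigma$ of the dual space $U^*$. It is \emph{valid} if it satisfies every clause whose variables all belong to $U$. For $W\le U$ we write $\sigma[W]$ for the restriction of $\sigma$ to $W$, and $A[W]=\{\sigma[W]:\sigma\in A\}$ for $A\subseteq U^*$.

\begin{definition}[\textbf{Consistent family}]
A \emph{family} on $\V$ gives each $U\in\V$ a set $L_U$ of valid assignments, called its \emph{list}. Its \emph{width} is $M=\max_U|L_U|$. The family is \emph{$\eta$-consistent} if $M\ge1$ and
\[
\bigl|L_U[W]\sd L_W\bigr|\le\eta M\qquad\text{for all } U,W\in\V \text{ with } W\le U .
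\]
\end{definition}

In particular, for such $W\le U$ an $\eta$-consistent family satisfies
\begin{equation}\label{eq:steps}
|L_U|\ge|L_W|-\eta M\qquad\text{and}\qquad |L_W|\ge\bigl|L_U[W]\bigr|-\eta M .
\end{equation}

\paragraph{Overview of the Analysis.}
A monotone circuit can test whether given lists contain a $0$-consistent family. A satisfying assignment yields such a family with one entry per view. We therefore want a system of $\nu^{c_0}$ views, each of dimension $O(\log\nu)$, in which a no formula has no consistent family of width at most $g$.

Consider a longest list. Passing to a larger view cannot shorten it. Passing to a well-chosen hash of a view hardly shortens it, since it has at most $g$ entries. We design the system so that these two moves lead from any view to one of a few special views, called hubs. The list of that hub is almost as long as any list can be, so its entries have almost no room to branch when we add the variables of a clause to the view. A typical entry therefore determines a global assignment that satisfies most clauses.

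Lemma~\ref{lem:outer} carries out this plan with views of polylogarithmic dimension. Lemma~\ref{lem:inner} uses the same argument inside each view to reduce the dimension. The number of views does not grow with $C$ because each hash is chosen from only polylogarithmically many.

\paragraph{Hashing.}
We use the following form of the expanders of \cite{GUV}. Appendix~\ref{app:missing} derives the parameters from their theorem and proves Lemmas~\ref{lem:rows} and~\ref{lem:unique}.

\begin{fact}[\textbf{Linear lossless expanders}]\label{fact:guv}
Let $a,d\ge1$ and $G\ge2$ be integers, and let $0<\theta\le\frac12$. There are $\F_2$-linear maps $h_1,\dots,h_q:\F_2^d\to\F_2^b$, computable in time polynomial in $q$, with
\[
4\le q\le\bigl(2d\lceil\log G\rceil/\theta\bigr)^{a+1}\qquad\text{and}\qquad G\le 2^b\le q\,G^{1+1/a},
\]
such that $\frac1q\sum_{s}|h_s(A)|\ge(1-\theta)|A|$ for every $A\subseteq\F_2^d$ with $|A|\le G$.
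\end{fact}

In this section we fix $a=1$, $d=\lambda^5$, $G=2g$ and $\theta=\lambda^{-146}$. Then $q\le\lambda^{308}$ and $3\le b=O(\lambda)$. The constant in the bound on $b$ depends on $C$, but the exponent in the bound on $q$ does not.

Let $Y$ be a subspace of a coordinate space over $\F_2$, with $\dim Y\le\lambda^5$. Its reduced echelon basis identifies $Y^*$ with a subspace of $\F_2^{\lambda^5}$. The $b$ output bits of $h_s$ are linear functions on $Y^*$, hence elements of $Y$. We denote their span by $Y^{(s)}\le Y$. Thus $\dim Y^{(s)}\le b$, and two elements of $Y^*$ agree on $Y^{(s)}$ exactly when they collide under $h_s$.

\begin{lemma}[\textbf{Hashing several rows at once}]\label{lem:rows}
Let $Z$ be any set, and let $A\subseteq Z\times(Y^*)^{\rho}$ have at most $2g$ elements. For some $s\in[q]$, restricting each of the last $\rho$ components to $Y^{(s)}$ leaves at least $(1-\rho\theta)|A|$ distinct tuples.
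\end{lemma}

The next lemma makes precise what it means to have no room to branch. For $P\le R$ in $\V$ and $\sigma\in L_P$, let $f_R(\sigma)$ be the extension of $\sigma$ in $L_R$ if there is exactly one, and leave it undefined otherwise.

\begin{lemma}[\textbf{Unique extensions}]\label{lem:unique}
Consider an $\eta$-consistent family of width $M$, and let $\delta\ge\eta$. Let $P\le R'\le R$ be views of the system with $|L_R|,|L_{R'}|\le|L_P|+\delta M$. Then, for all but at most $7\delta M$ entries $\sigma\in L_P$, both $f_R(\sigma)$ and $f_{R'}(\sigma)$ are defined and $f_R(\sigma)[R']=f_{R'}(\sigma)$.
\end{lemma}

\paragraph{A System with Few Views.}
We first control the number of views and allow their dimension to be polylogarithmic.

\begin{lemma}\label{lem:outer}
We can construct in polynomial time a system $\V_0$ of at most $\nu^{c_1}$ views of dimension at most $\lambda^5$, where $c_1$ is an absolute constant, such that for a no formula there is no $\lambda^{-2}$-consistent family on $\V_0$ of width at most $g$.
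\end{lemma}

\begin{proof}
Let $m$ be the least integer with $\lambda^m\ge\nu$, so that $m\le\lambda$ and $\lambda^m\le\lambda\nu$. Let $F=\F_2^{\lambda}$ and $E_i=F^{\otimes i}$, with $E_0=\F_2$. After adding unused variables, we identify the variables with the standard basis of $E=E_m$.

\emph{Construction.} For each string $\bs\in[q]^i$ with $i\le m$, define $P_{\bs}\le E_i$ by
\[
P_{\emptyset}=E_0,\qquad P_{\bs s}=(P_{\bs}\otimes F)^{(s)} .
\]
These spaces have dimension at most $b$, and the hashes are defined because $b\lambda\le\lambda^5$. A \emph{hub} is a space $P_{\bs}$ with $|\bs|=m$. A \emph{source} is a space $R=P+S$, where $P$ is a hub and $S$ is spanned by at most three variables.

For a source $R$ and $0\le i<m$, let $R_i\le E_{m-i}$ be spanned by all slices of tensors in $R$ obtained by fixing their first $i$ indices. Put $R_m=E_0$. Then $R_0=R$ and $R_i\le F\otimes R_{i+1}$. We claim that $\dim R_i\le b^2+3$. Indeed, the hub $P$ lies in $P_{\bs}\otimes E_{m-i}$, where $\bs$ consists of the first $i$ symbols of its string. So each of its at most $b$ basis vectors has the form $\sum_{j\le b}p_j\otimes e_j$ with $p_j\in E_i$, and the slices of that vector lie in the span of the $e_j$. A variable has only one nonzero slice.

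The system $\V_0$ consists of the spaces
\begin{equation}\label{eq:outer}
P_{\bs}\otimes R_i\quad(0\le i\le m)\qquad\text{and}\qquad P_{\bs}\otimes F\otimes R_{i+1}\quad(0\le i<m),
\end{equation}
over all sources $R$ and all $\bs\in[q]^i$. It includes the sources ($i=0$) and the hubs ($i=m$). Its views have dimension at most $b\lambda(b^2+3)\le\lambda^5$. Since $q^m\le(\lambda\nu)^{308}$, there are at most $\nu^{c_1}$ of them for an absolute constant $c_1$.

\emph{Reaching a hub.} Suppose we have an $\eta$-consistent family of width $M\le g$, where $\eta=\lambda^{-2}$. From a view $P_{\bs}\otimes R_i$ with $i<m$ we move up to $P_{\bs}\otimes F\otimes R_{i+1}$. By \eqref{eq:steps}, the list size drops by at most $\eta M$.

Now let $Y=P_{\bs}\otimes F$ and $\rho=\dim R_{i+1}\le\lambda^3$. A basis of $R_{i+1}$ identifies $(Y\otimes R_{i+1})^*$ with $(Y^*)^{\rho}$, and restricting to $Y^{(s)}\otimes R_{i+1}$ means restricting each component to $Y^{(s)}$. By Lemma~\ref{lem:rows} and \eqref{eq:steps}, for some $s$ we can move down to $P_{\bs s}\otimes R_{i+1}$ with a drop of at most $(\rho\theta+\eta)M\le2\eta M$.

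Start at a view whose list has size $M$. After at most $m$ moves of each kind we reach a hub $P$ with $|L_P|\ge(1-\delta)M$, where $\delta=3/\lambda$. Hence every list has size at most $|L_P|+\delta M$.

\emph{Decoding.} For $\sigma\in L_P$, let $x_\sigma$ be the truth assignment that gives each variable $v$ its value under $f_{P+\langle v\rangle}(\sigma)$, or $0$ if this is undefined. Fix a clause, and let $S$ be the span of its variables. Apply Lemma~\ref{lem:unique} to $P\le P+\langle v\rangle\le P+S$ for each of these variables $v$. For all but at most $21\delta M$ entries $\sigma$, the assignment $x_\sigma$ agrees on $S$ with the valid assignment $f_{P+S}(\sigma)$, and so it satisfies the clause. By averaging, some $x_\sigma$ violates at most a $21\delta/(1-\delta)<\gamma$ fraction of the clauses. This is impossible for a no formula.
\end{proof}

\paragraph{Reducing the Dimension.}
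A view of dimension $\lambda^5$ has too many assignments to enumerate. We simulate it by smaller views that scan it block by block and keep a running hash.

\begin{lemma}\label{lem:inner}
Let $\V$ be a system of views of dimension at most $d\le\lambda^5$. We can construct in polynomial time a system $\V'$ of at most $\nu^4|\V|^2$ views of dimension at most $3b+2+2d/\sqrt{\lambda}$, with the following property. If $\theta\le\eta\le\lambda^{-20}$ and $\V'$ has an $\eta$-consistent family of width at most $g$, then $\V$ has a $\lambda^{18}\eta$-consistent family of width at most $g$.
\end{lemma}

\begin{proof}
\emph{Construction.} Let $\kappa=\lceil\sqrt\lambda\rceil$, and fix $U\in\V$. Split it into blocks, $U=B_1\oplus\dots\oplus B_\kappa$, with $\dim B_i\le\lceil d/\kappa\rceil$. In this proof, for any $Q\le U$ we write $Q_i$ for the projection of $Q$ onto $B_{i+1}\oplus\dots\oplus B_\kappa$. Thus
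\[
Q_0=Q,\qquad Q_\kappa=0,\qquad Q_{i-1}\le B_i+Q_i .
\]
Define $P_{\emptyset}=0$, and $P_{\bs s}=(P_{\bs}+B_{i+1})^{(s)}$ for $\bs\in[q]^i$ with $i<\kappa$. We associate four kinds of subspaces with $U$.
\begin{itemize}
\item Its \emph{hubs} are the spaces $P_{\bs}$ with $|\bs|=\kappa$.
\item Its \emph{probes} are its hubs, the spans of one, two or three variables belonging to $U$, and the spaces $W^{(s)}$ for all $s\in[q]$ and all $W\in\V$ with $W\le U$.
\item Its \emph{sources} are the spaces $Q$, $P+Q_j$, $P+B_j$ and $P+B_j+Q_j$, over all its hubs $P$, all its probes $Q$, and all $j$ for which they are defined.
\item Its \emph{small views} are the spaces $P_{\bs}+R_i$ for $0\le i\le\kappa$ and $P_{\bs}+B_{i+1}+R_{i+1}$ for $0\le i<\kappa$, over all its sources $R$ and all $\bs\in[q]^i$.
\end{itemize}
Every source is a small view (take $i=0$), and hence so is every probe. Let $\V'$ be the set of small views of all $U\in\V$.

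Probes have dimension at most $b$, sources at most $2b+\lceil d/\kappa\rceil$, and small views at most $3b+2\lceil d/\kappa\rceil$. There are at most $2q^\kappa\le\nu$ strings $\bs$. Since $U$ contains at most $\lambda^5$ variables, it has at most $\nu+\lambda^{15}+q|\V|\le2\nu|\V|$ probes. It therefore has at most $16(\kappa+1)\nu^3|\V|\le\nu^4|\V|$ small views.

\emph{Reaching a hub.} Take an $\eta$-consistent family on $\V'$ of width $M\le g$, and put $\delta=3\kappa\eta$. Moving up from $P_{\bs}+R_i$ to $P_{\bs}+B_{i+1}+R_{i+1}$ loses at most $\eta M$ entries. An assignment to the latter view is determined by its restrictions to $R_{i+1}$ and to $Y=P_{\bs}+B_{i+1}$. So Lemma~\ref{lem:rows}, with $Z=R_{i+1}^*$ and $\rho=1$, lets us move down to some $P_{\bs s}+R_{i+1}$ and lose at most $(\theta+\eta)M\le 2\eta M$ entries. From any small view of $U$ we thus reach a hub of $U$ with a total loss of at most $\delta M$. Let $P$ be a hub of $U$ with the longest list. Then
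\begin{equation}\label{eq:tight}
|L_R|\le|L_P|+\delta M\qquad\text{for every small view $R$ of $U$.}
\end{equation}

\emph{Decoding.} For $\sigma\in L_P$, define $x_\sigma\in U^*$ to agree on each block $B_j$ with $f_{P+B_j}(\sigma)$, or to vanish on $B_j$ if this is undefined. We claim that for every probe $Q$ of $U$,
\begin{equation}\label{eq:probe}
f_{P+Q}(\sigma)\text{ is defined and agrees with }x_\sigma\text{ on }Q
\end{equation}
for all but at most $21\kappa\delta M$ entries $\sigma$.

For each $j\in[\kappa]$, apply Lemma~\ref{lem:unique} with $R=P+B_j+Q_j$ and with $R'$ equal to each of $P+B_j$, $P+Q_j$ and $P+Q_{j-1}$. This is allowed by \eqref{eq:tight}. Let $\sigma$ avoid the exceptions of all $3\kappa$ applications. We show by downward induction on $j$ that $f_{P+Q_j}(\sigma)$ agrees with $x_\sigma$ on $Q_j$. This is trivial for $j=\kappa$. If it holds for $j$, then $f_R(\sigma)$ agrees with $x_\sigma$ on both $Q_j$ and $B_j$. By linearity they agree on $Q_{j-1}$, which gives the statement for $j-1$. The case $j=0$ is \eqref{eq:probe}.

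Let $\widehat L_U$ be the set of those $x_\sigma$ that are valid. At most $\lambda^{15}$ probes are spanned by up to three variables, and $x_\sigma$ is valid whenever \eqref{eq:probe} holds for all of them. Now fix any probe $Q$, and let $J$ be the set of $\sigma\in L_P$ such that $x_\sigma$ is valid and \eqref{eq:probe} holds for $Q$. Then $|L_P\setminus J|\le e$, where $e=42\lambda^{15}\kappa\delta M$. The set $\{x_\sigma[Q]:\sigma\in J\}$ is contained in both $\widehat L_U[Q]$ and $L_{P+Q}[Q]$. It misses at most $e$ elements of the first. As $f_{P+Q}$ is injective, it misses at most $|L_{P+Q}|-|J|\le e+\delta M$ elements of the second. Together with the consistency of the pair $Q\le P+Q$, this gives
\begin{equation}\label{eq:close}
\bigl|\widehat L_U[Q]\sd L_Q\bigr|\le 2e+2\delta M\le\lambda^{17}\eta M\qquad\text{for every probe $Q$ of $U$.}
\end{equation}

\emph{The new family.} Every $\widehat L_U$ has at most $M$ elements. Some $U$ has a small view whose list has size $M$. For this $U$, \eqref{eq:tight} and \eqref{eq:close} with $Q=P$ give $|\widehat L_U|\ge M/2$. So the width of $\widehat L$ lies between $M/2$ and $M$.

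Finally, let $W\le U$ be views of $\V$, and put $A=\widehat L_U[W]$ and $A'=\widehat L_W$. Since $|A\cup A'|\le2M\le2g$, Fact~\ref{fact:guv} provides a space $Q=W^{(s)}$ with $|(A\cup A')[Q]|\ge|A\cup A'|-2\theta M$. Therefore
\[
|A\sd A'|=2|A\cup A'|-|A|-|A'|\le\bigl|A[Q]\sd A'[Q]\bigr|+4\theta M .
\]
The space $Q$ is a probe of both $U$ and $W$. By \eqref{eq:close}, the right-hand side is at most $(2\lambda^{17}+4)\eta M\le\lambda^{18}\eta\cdot M/2$. Hence $\widehat L$ is $\lambda^{18}\eta$-consistent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:circuit}]
Apply Lemma~\ref{lem:inner} eight times, starting from $\V_0$, and call the result $\V$. The dimension bound stays at most $\lambda^5$ throughout, and it ends at $O(b)+2^8\lambda^5/\lambda^4=O(\lambda)$. The number of views is at most $\nu^{c_0}$ for an absolute constant $c_0$.

For a no formula, $\V$ has no $0$-consistent family of width at most $g$. Indeed, such a family is $\theta$-consistent, and eight uses of Lemma~\ref{lem:inner} would give a family on $\V_0$ of width at most $g$ that is $\lambda^{144}\theta$-consistent. Since $\lambda^{144}\theta=\lambda^{-2}$, this contradicts Lemma~\ref{lem:outer}.

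The circuit has an input $y^0_{U,\sigma}$ for each $U\in\V$ and each valid $\sigma\in U^*$. The number $H$ of these inputs is polynomial in $\nu$. For $\ell=0,\dots,H-1$, it computes
\[
y^{\ell+1}_{U,\sigma}\;=\;\bigwedge_{W\le U}y^{\ell}_{W,\sigma[W]}\;\wedge\;\bigwedge_{U'\ge U}\;\bigvee_{\sigma':\,\sigma'[U]=\sigma}y^{\ell}_{U',\sigma'} ,
\]
where $W$ and $U'$ range over $\V$, and $\sigma'$ over valid assignments to $U'$. The output is the disjunction of all $y^H_{U,\sigma}$.

The term $W=U$ ensures that the set of true pairs $(U,\sigma)$ only shrinks as $\ell$ grows, so it is stable after $H$ rounds. If the stable set is nonempty, it is a $0$-consistent family, and its width is at most the number of true inputs. This proves the claim for no formulas. For a yes formula, make true the restrictions of one satisfying assignment to all the views. These $|\V|$ pairs survive every round.

Some of the disjunctions may be empty. To avoid constants, add $g+1$ new inputs, and give their conjunction to every disjunction as an extra argument. This changes nothing when at most $g$ inputs are true, and accepted sets remain accepted. Finally, split each disjunction into \OR\ gates of fan-in two, treating a disjunction of one argument as an \AND\ gate.
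\end{proof}

\begin{remark}
The size of $\Gamma$ is a large power of $g$, so Theorem~\ref{th:circuit} alone gives a hardness factor that is only a small power of the size. What the next section needs is that the yes case uses an arbitrarily small power of $g$.
\end{remark}

\section{Amplifying the Gap}\label{sec:amplify}

Substituting $\Gamma$ into its own inputs to depth $t$ raises both the gap and the size to the power $t$. In the no case, however, the argument uses only $g^j$ of the copies at depth $j$. An expander lets us keep only slightly more than that many distinct copies. We also replicate depth $j$ exactly $g^{t-j}$ times, so that forcing gates is equally expensive at all depths.

\paragraph{Parameters.}
Fix an integer $a\ge5/\epsilon$, and let $\Gamma$ be the circuit of Theorem~\ref{th:circuit} for $C=a(c_0+1)$ and $g=\nu^C$. Let $I$ be its set of inputs, and let $|\Gamma|$ be its number of inputs and wires. Choose a constant multiple $t$ of $a$ with $|\Gamma|\le g^{t/a}$, and put
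\[
K=g^t,\qquad K_0=K^{1-2/a},\qquad N=K^{1+3/a}.
\]

We now use Fact~\ref{fact:guv} with this $a$ and with $\theta=\frac12$. Let $X$ be a set and $G\ge2$ an integer, with $|X|$ and $G$ polynomial in $\nu$. Encode $X$ by bit strings of length $O(\log\nu)$, and let $\Lambda(x)=\{(s,h_s(x)):s\in[q]\}$. This is a subset of $X'=[q]\times\F_2^b$. For some $D=(\log\nu)^{O(1)}$ we have
\[
|\Lambda(x)|\le D,\qquad 2G\le|X'|\le D^2G^{1+1/a},\qquad |\Lambda(A)|\ge2|A|\ \text{ whenever } |A|\le G,
\]
where $\Lambda(A)=\bigcup_{x\in A}\Lambda(x)$. We call $\Lambda$ a \emph{$G$-expander} from $X$ to $X'$. We need only constantly many expanders, so one $D$ serves for all of them.

Let $X_0=\{*\}$. For $0\le j<t$, let $\Lambda_j$ be a $g^{j+1}$-expander from $X_j\times I$ to a set that we name $X_{j+1}$. Let $\Lambda_t$ be a $K_0$-expander from $X_t$. Its range has size at most $D^2K^{1-1/a}\le K$, so we regard it as a subset of $[g]^t$.

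\paragraph{The Network.}
For $0\le j\le t$, \emph{layer} $j$ has a node $v(j,x,\bc)$, called a \emph{cell}, for each $x\in X_j$ and $\bc\in[g]^{t-j}$. We write $\bc^-$ for the string $\bc$ without its last symbol. Each cell belongs to its own \emph{module}.
\begin{itemize}
\item For $j<t$, the module is a copy of $\Gamma$ whose output gate is the cell. Its input $i$ is an \AND\ node with in-neighbors $v(j+1,y,\bc^-)$ for all $y\in\Lambda_j(x,i)$.
\item For $j=t$, the module consists of the cell and its only in-neighbor $z(x)$. The node $z(x)$ is an \AND\ node with in-neighbors $v(0,*,\bc')$ for all $\bc'\in\Lambda_t(x)$.
\end{itemize}
A layer has at most $D^2K^{1+1/a}$ modules, and at most $D|\Gamma|$ arcs end in each module. The size of the network is therefore at most $(t+1)D^3K^{1+2/a}\le N$, which is polynomial in $\nu$.

\begin{proof}[Proof of Theorem~\ref{th:network}]
\emph{Yes formulas.} Let $I_0$ be a set of at most $\nu^{c_0}$ inputs that $\Gamma$ accepts. Put $Y_0=X_0$ and $Y_{j+1}=\Lambda_j(Y_j\times I_0)$, and seed the cells of layer $t$ with $x\in Y_t$. They have in-degree one, and their number is at most
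\[
(\nu^{c_0}D)^t\le\nu^{(c_0+1)t}=K^{1/a}\le N^{\epsilon}.
\]
By downward induction on $j$, every cell $v(j,x,\bc)$ with $x\in Y_j$ becomes active. In particular all cells of layer $0$ do. This activates every $z(x)$, and then all of layer $t$. Every gate of $\Gamma$ is true when all its inputs are, so all other nodes follow.

\emph{No formulas.} Suppose there is a target set of $f<K_0$ nodes. Call a module, and also its cell, \emph{forced} if the module contains a seed. Let $f_j$ be the number of forced cells in layer $j$. Layer $t$ has at least $2K$ cells, so at least $K_0$ of them are not forced. Activate the nodes one at a time, and stop at a moment when exactly $K_0$ unforced cells of layer $t$ are active. At that moment, let $n_{j,\bc}$ be the number of $x\in X_j$ for which $v(j,x,\bc)$ is active, and define
\[
\alpha_j=\sum_{\bc\in[g]^{t-j}}\min\{n_{j,\bc},\,g^j\}.
\]
Clearly $\alpha_t\le K_0+f_t$. Also, $\alpha_0$ is the number of active cells in layer $0$, so the expansion of $\Lambda_t$ gives $\alpha_0\ge2K_0$. We claim that
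\begin{equation}\label{eq:layers}
\alpha_j\le\alpha_{j+1}+f_j\qquad\text{for } 0\le j<t .
\end{equation}

Fix $j$ and $\bc$. Let $f_{j,\bc}$ be the number of forced cells $v(j,\cdot,\bc)$. Let $p$ be the number of unforced active ones, or $g^j$ if that is smaller, and choose $p$ of them. In each chosen module the active inputs form a set that $\Gamma$ accepts, so we can pick $g$ of them. This gives $pg\le g^{j+1}$ pairs in $X_j\times I$. The corresponding \AND\ nodes are not seeds, so all their in-neighbors are active. The expansion of $\Lambda_j$ gives $n_{j+1,\bc^-}\ge pg$. Hence
\[
\min\{n_{j,\bc},\,g^j\}\le f_{j,\bc}+p\le f_{j,\bc}+\frac1g\min\{n_{j+1,\bc^-},\,g^{j+1}\}.
\]
Each string $\bc^-$ arises from exactly $g$ strings $\bc$, so summing over $\bc$ proves \eqref{eq:layers}.

Adding up \eqref{eq:layers} gives $2K_0\le K_0+f$, a contradiction. Every target set thus has at least $K_0$ nodes, and $K_0\ge N^{1-\epsilon}$ because $a\ge5/\epsilon$.
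\end{proof}

\section{Beyond Triplets}\label{sec:beyond}

The network of Section~\ref{sec:amplify} also settles the two other problems from the introduction.

\paragraph{Target Set Selection.}
We only have to make the arcs undirected, which a standard one-way gadget does (compare \citealp{Chen,CNW}).

\begin{corollary}\label{cor:tss}
For every $\epsilon>0$, target set selection in undirected graphs with $n$ vertices and $O(n)$ edges is NP-hard to approximate within $n^{1-\epsilon}$.
\end{corollary}

\begin{proof}
Give each \AND\ node a threshold equal to its in-degree, and each \OR\ node threshold one. Replace every arc $u\to v$ by a $4$-cycle $e_1e_2e_3e_4$ on new vertices, together with the edges $ue_1$ and $e_3v$. The threshold of $e_3$ is two, and the other three thresholds are one. The graph has $n\le 5N$ vertices and at most $\frac32n$ edges.

An active $u$ activates the whole cycle. So a target set of the network is a target set of the graph, and in a target set of the graph we may replace any seed on the cycle by $u$. Once no seed lies on the cycle, its first active vertex can only be $e_1$, and only after $u$ is active. Thus, while an original node is inactive, its active neighbors all lie on cycles of incoming arcs with active tails, one per arc. The seeds are then a target set of the network as well. The two optima are equal, and we apply Theorem~\ref{th:network} with a smaller $\epsilon$.
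\end{proof}

\paragraph{Monotone Satisfying Assignments.}
Here we remove the feedback arcs.

\begin{corollary}\label{cor:mmsa}
For every $\epsilon>0$, given a monotone circuit with $n$ inputs and wires in total, it is NP-hard to approximate the smallest size of an accepted set within $n^{1-\epsilon}$.
\end{corollary}

\begin{proof}
Delete the nodes $z(x)$, make the cells of layer $t$ the inputs, and output the conjunction of the cells of layer $0$. This circuit has size $O(N)$. For a yes formula it accepts a set of at most $K^{1/a}$ inputs. For a no formula, evaluate the circuit on an accepted set and call the true gates active. The proof of \eqref{eq:layers} applies with $f_j=0$ for $j<t$, so the set has at least $\alpha_t\ge\alpha_0=K$ elements. The ratio $K^{1-1/a}$ exceeds $n^{1-\epsilon}$ when $a$ is large enough.
\end{proof}

\section{Conclusion}
We showed that conflicting triplet constraints are NP-hard to repair within a factor of $n^{1-\epsilon}$, so the ratio of the top-down minimum cut algorithm has the best possible exponent. The proof reads the dependencies among triplets as a monotone circuit, and it gives the same tight bound for target set selection and for monotone circuits. Our circuits have large depth and reuse their gates, so the result does not extend as it stands to monotone formulas or to label cover. Our instances are also sparse, and the result says nothing about inputs that have a triplet for every three points.

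\appendix
\section{Supplementary Materials}\label{app:missing}
\subsection{Deferred proofs from Section~\ref{sec:lists}}

\begin{proof}[Derivation of Fact~\ref{fact:guv} from \cite{GUV}]
Theorem~3.3 of \cite{GUV} states the following. Let $\Pi$ be an irreducible polynomial of degree $d$ over $\F_q$, and let $h,r$ be positive integers. Join each polynomial $f$ over $\F_q$ of degree less than $d$ to the $q$ tuples
\[
\bigl(s,\ f(s),\ (f^{h}\bmod\Pi)(s),\ \dots,\ (f^{h^{r-1}}\bmod\Pi)(s)\bigr),\qquad s\in\F_q .
\]
Then every set $A$ of at most $h^r$ polynomials has at least $\bigl(q-(d-1)(h-1)r\bigr)|A|$ neighbors.

Let $p$ be the least power of two that is at least $d\lceil\log G\rceil/\theta$, so $p\ge2$. Take $h=p^a$, $q=p^{a+1}$ and $r=\lceil\log G/\log h\rceil$. Then $h^{r-1}<G\le h^r$ and $dhr\le\theta q$. Identify $\F_2^d$ with the polynomials of degree less than $d$ that have coefficients in $\F_2$. Let $h_s(f)$ be the last $r$ entries of the tuple above, written as $b=r\log q$ bits. The number of neighbors of $A$ is $\sum_s|h_s(A)|$, which gives the expansion bound. Moreover,
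\[
G\le 2^b=q\cdot(h^{r-1})^{1+1/a}\le q\,G^{1+1/a}.
\]
Since $h$ is a power of the characteristic, each $h_s$ is $\F_2$-linear, as observed by \cite{Cheraghchi}. The field and the polynomial $\Pi$ can be found deterministically in time polynomial in $q$~\citep{Shoup}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rows}]
For each $s$ we discard some tuples so that the rest remain distinct. Fix $j\in[\rho]$ and a prefix $\pi=(z,y_1,\dots,y_{j-1})$. The \emph{weight} of $y\in Y^*$ is the number of tuples of $A$ that begin with $(\pi,y)$. Order the values of positive weight by nonincreasing weight. Discard a value $y$, and all tuples that begin with $(\pi,y)$, if $y$ collides under $h_s$ with an earlier value.

For each integer $w\ge1$, the set $A_w$ of values of weight at least $w$ is an initial segment of this order. So exactly $|A_w|-|h_s(A_w)|$ of its members are discarded. By Fact~\ref{fact:guv}, this is at most $\theta|A_w|$ on average over $s$. Summing over $w$, we discard on average at most a $\theta$ fraction of the tuples with prefix $\pi$. Summing over $\pi$ and $j$, for some $s$ we discard at most $\rho\theta|A|$ tuples in total.

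Consider two distinct surviving tuples. If they differ in their $Z$-component, they remain distinct. Otherwise they share a prefix $\pi$ that is followed by two different surviving values, and these do not collide under $h_s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unique}]
Let $n_0$ be the number of entries of $L_P$ with no extension in $L_R$, and let $n_2$ be the number with at least two. Consistency gives $n_0\le\delta M$. Counting extensions gives $|L_R|\ge|L_P|-n_0+n_2$, so $n_2\le2\delta M$. Thus $f_R$ is undefined on at most $3\delta M$ entries, and the same holds for $f_{R'}$.

For the remaining entries $\sigma$, the restrictions $f_R(\sigma)[R']$ are pairwise distinct, because they extend distinct entries of $L_P$. By consistency, at most $\delta M$ of them lie outside $L_{R'}$. Each of the others is an extension of $\sigma$ in $L_{R'}$, and so it equals $f_{R'}(\sigma)$.
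\end{proof}

\end{document}
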